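\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amssymb,amsthm,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathscr F}
\newcommand{\K}{\mathcal K}
\newcommand{\Fcr}{F_{\mathrm{cr}}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title[Bores and generic rigidity]{Existence of bores and generic rigidity for stratified water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two-dimensional steady gravity waves on stably stratified water with a free surface and no stagnation. When the density is constant there are no bores, and every solitary wave is supercritical and symmetric. We show that the first statement fails under stratification: there are smooth density and velocity profiles that carry an exact bore of large amplitude, with no ripples on either side.

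We then prove that the constant density picture is nevertheless the typical one, with no restriction on amplitude or shape. For any given current, including none, and a generic density, there are no bores at any speed, and subcritical solitary waves occur for at most countably many speeds. If the current is generic as well, then every solitary wave is symmetric, and none is slower than the first internal long wave. Under a rigid lid, the same arguments show that solitary waves of the second and higher modes are exceptional. The proof uses finely layered stratifications as test perturbations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Stratification gives a body of water infinitely many long-wave modes. The fastest one lifts the whole water column. The others are internal, and in the ocean they organize into solitary waves and into bores, which are steady transitions from one horizontal current to another \cite{HM}. An internal wave is slower than long surface waves, so beneath a free surface it is in resonance with a linear wave of finite length. One expects it to shed a train of ripples unless some cancellation takes place. This paper asks whether such cancellations can happen, and how often.

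For water of constant density without stagnation the qualitative theory is complete. There are no bores, and every solitary wave is supercritical, symmetric, and monotone \cite{W15,KLW}. Chen, Walsh, and Wheeler \cite{CWW} constructed large-amplitude supercritical solitary waves for arbitrary stable stratifications, and they recovered part of this picture under sign conditions. They excluded bores in which all streamlines are displaced in the same direction, and they proved symmetry for supercritical waves of elevation. They also observed that the argument against general bores does not seem to survive stratification.

We show that no such argument exists, because bores do. We also show that for generic data the sign conditions can be dropped altogether. The only departure from the constant density theory is then a possible countable set of subcritical speeds.

The setting is that of \cite{CWW}. Take the upstream depth and the gravitational constant to be $1$, and work in the frame of the wave. The fluid occupies $\{0<y<1+\eta(x)\}$, and its relative velocity $\mathbf u$, density $\varrho$, and pressure $\mathsf P$ satisfy
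\begin{equation}\label{euler}
 \mathbf u\cdot\nabla\varrho=0,\qquad
 \varrho\,\mathbf u\cdot\nabla\mathbf u+\nabla\mathsf P=-\varrho\,\mathbf e_y,\qquad
 \nabla\cdot\mathbf u=0 .
\end{equation}
The velocity is tangent to the bed and to the surface, and $\mathsf P$ is constant on the surface. We assume that there is no horizontal stagnation, $\sup\mathbf u\cdot\mathbf e_x<0$. Upstream,
\begin{equation}\label{upstream}
 \mathbf u\to(-FU(y),0),\qquad \varrho\to\rho(y),\qquad \eta\to0\qquad\text{as }x\to-\infty .
\end{equation}
The parameter $F>0$ is the Froude number, and the \emph{data} $(\rho,U)$ belong to
\[
 \mathscr P:=\{\rho\in C^\infty([0,1]):\rho>0,\ \rho'<0\},\qquad
 \mathscr U:=\{U\in C^\infty([0,1]):U>0\}.
\]
Constant $U$ corresponds to water at rest ahead of the wave. We do not normalize $U$, since this would only rescale $F$.

A flow is \emph{laminar} if it does not depend on $x$. By a \emph{wave} we mean a smooth nonlaminar solution that converges exponentially to \eqref{upstream} as $x\to-\infty$, and to some laminar flow as $x\to+\infty$. It is \emph{solitary} if the two limits agree and a \emph{bore} if they do not. It is \emph{symmetric} if its streamlines are even about some vertical line.

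The speeds of linear long waves form a sequence $\Fcr=F_0>F_1>F_2>\cdots$. Here $\Fcr$ belongs to the surface mode and $F_1$ to the first internal mode. The upstream flow is \emph{supercritical} if $F>\Fcr$, \emph{subcritical} if $F<\Fcr$, and \emph{resonant} if $F$ is one of the $F_j$. The same terms apply to the downstream flow. Convergence to a nonresonant laminar flow is automatically exponential (Lemma~\ref{tails}).

\subsection{Statement of results}

\subsubsection*{Existence theory}
Our first theorem shows that the monotonicity hypothesis in \cite[Theorem~4.8]{CWW} cannot be removed.

\begin{theorem}[Existence of bores]\label{thm bore}
For every $\varepsilon>0$ there are $\rho\in\mathscr P$ with $\max\rho<(1+\varepsilon)\min\rho$, $U\in\mathscr U$, and $F>0$ for which \eqref{euler}--\eqref{upstream} has a bore with a free surface. The upstream and downstream heights of some streamline differ by more than one eighth of the depth.
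\end{theorem}

\subsubsection*{Qualitative theory}
In the supercritical range, sign conditions turn out to be unnecessary for all data.

\begin{proposition}[Supercritical flows]\label{prop super}
Let $(\rho,U)\in\mathscr P\times\mathscr U$. Every solitary wave with $F>\Fcr$ is a symmetric and monotone wave of elevation. Both end states of any bore are subcritical.
\end{proposition}

The main results concern the remaining range. We say that a property holds for \emph{generic} data if it fails only on a meager set in the $C^\infty$ topology. Our exceptional sets are in fact contained in countably many zero sets of nontrivial analytic functions. They do not depend on $F$.

\begin{theorem}[Generic density]\label{thm density}
Fix any $U\in\mathscr U$. For generic $\rho\in\mathscr P$ the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item There is no bore, for any value of $F$.
\item There are at most countably many $F\le\Fcr$ for which a solitary wave exists. None of them is less than $F_1$, with the possible exception of $F_2,F_3,\dots$.
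\end{enumerate}
\end{theorem}

\begin{theorem}[Generic density and current]\label{thm joint}
For generic $(\rho,U)\in\mathscr P\times\mathscr U$ the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item There is no bore, for any value of $F$.
\item Every solitary wave is symmetric.
\item There is no solitary wave with $F\le F_1$. Up to translation, there are at most countably many with $F_1<F\le\Fcr$.
\item Near each supercritical solitary wave, the symmetric solutions form a single real-analytic curve, up to translation.
\end{enumerate}
\end{theorem}

In particular, for generic data the curve constructed in \cite{CWW} has no secondary bifurcations. The proofs also apply to flow in a channel.

\begin{theorem}[Channel flows]\label{thm lid}
Replace the free surface by a rigid lid, and let $\Fcr=F_0>F_1>\cdots$ be the corresponding long-wave speeds. Then Theorem~\ref{thm density}(b) and Theorem~\ref{thm joint}(c) remain true, and so does Theorem~\ref{thm joint}(b) for $F\le\Fcr$.
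\end{theorem}

\begin{remark}
(i) The bores of Theorem~\ref{thm bore} ride on a strongly sheared current, and we make no claim about their stability. By Theorem~\ref{thm density}(a), their data are necessarily exceptional.

(ii) We do not decide here whether the countably many subcritical speeds are attained, or whether exceptional data can carry asymmetric solitary waves. Solutions that approach a resonant flow more slowly than any exponential are not covered.
\end{remark}

\subsection{History of the problem}

Craig and Sternberg \cite{CS} proved that supercritical irrotational solitary waves are symmetric, and conjectured that there are no others. For constant density with vorticity, Wheeler showed that supercritical waves are waves of elevation \cite{W13} and that there are no bores \cite{W15}. Kozlov, Lokharu, and Wheeler \cite{KLW} then excluded subcritical solitary waves. Their proof applies the maximum principle to a function built from the flow force. It also excludes bores, so by Theorem~\ref{thm bore} it has no full stratified analogue.

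Under a rigid lid, bores are well known to exist \cite{AT,Mak,CWW2}. With a free surface, studies of two-layer fluids and model equations typically find oscillations on at least one side \cite{DI,DVB,FDG}. Fronts forced by a nonconstant surface pressure have recently been constructed in \cite{ChuWZ}. We know of no earlier construction of an unforced bore with a free surface and no stagnation for the full Euler equations.

That subcritical internal solitary waves should usually have oscillatory tails was predicted asymptotically by Akylas and Grimshaw \cite{AG}. It was observed numerically by Vanden-Broeck and Turner \cite{VBT}, and waves with tails were constructed by Sun and Shen \cite{SS}. A count of dimensions suggests that localized waves have codimension one when there is a single resonance \cite{CMYK}. This agrees with the computations of Doak, Barros, and Milewski \cite{DBM1,DBM2}, who find second-mode waves without tails at special parameter values. The rigorous nonexistence theorems for problems of this kind, such as those of Sun \cite{Sun} and Lombardi \cite{Lom}, concern small amplitude and rest on exponential asymptotics. Theorems~\ref{thm density}--\ref{thm lid} justify the count of dimensions at every amplitude.

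Genericity theorems for elliptic equations are usually derived from the Sard--Smale theorem \cite{Smale}, with perturbations that depend on all the independent variables \cite{BP}. Henry \cite{Henry} used rapidly oscillating perturbations when too few directions are available. Our argument is in that spirit. It also borrows the idea of chattering from control theory \cite{Young}.

\subsection{Plan of the article}

The obstacle to the generic theorems is that the data depend only on the vertical variable. A first-order perturbation of the data tests the cokernel against one or two integrals along each streamline, and we see no way to get transversality from so little.

Suppose, however, that a wave persists for an open set of data. By analyticity it then persists for all uniformly close data, even when these are finely layered and unstably stratified. A finely layered fluid behaves like a fluid with a new relation between pressure and speed, and these relations form a very large family. In Section~\ref{sec form} we give a formulation that is linear in this relation. Section~\ref{sec lin} contains the linear theory. In Section~\ref{sec qual} we prove persistence under layering and deduce the qualitative results.

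Section~\ref{sec exist} constructs the bores. A fast upper layer acts as a nearly rigid lid with a single resonant wavenumber. Beneath it we place a bore consisting of two steps, whose ripples cancel. Two technical proofs are given in Appendix~\ref{app proofs}, and Appendix~\ref{app quotes} states the results we quote.

\section{Formulation}\label{sec form}

\subsection{Height function formulation}
Label each streamline by its upstream height $z\in[0,1]$, and write it as $y=z+w(q,z)$ with $q=x$. Put $R:=\R\times(0,1)$ and
\[
 \mu:=F^{-2},\quad m:=\rho U^2,\quad N:=-\mu\rho_z,\quad \nu:=\mu\rho(1),\quad J:=1+w_z,\quad \ell:=\sqrt{1+w_q^2}.
\]
With this label, the height equation of \cite[Section~2.3]{CWW}, which is equivalent to \eqref{euler}, reads
\begin{equation}\label{height}
 \Big(\frac{mw_q}{J}\Big)_q+p_z+Nw=0\ \text{ in }R,\qquad
 w|_{z=0}=0,\qquad (p-\nu w)|_{z=1}=0,
\end{equation}
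where
\[
 p:=\frac m2\Big(1-\frac{\ell^2}{J^2}\Big).
\]
The absence of stagnation means that $J$ lies between two positive constants. For a rigid lid the last condition in \eqref{height} is replaced by $w|_{z=1}=0$, and all terms containing $\nu$ are dropped.

A wave has $w\to0$ as $q\to-\infty$ and $w\to w_+(z)$ as $q\to+\infty$, exponentially with all derivatives. It is a bore exactly when $w_+\not\equiv0$. If streamlines are relabeled by $z+w_+(z)$, then $w-w_+$ solves a problem of the same form, with smooth stable data on a different interval. Statements about the upstream end therefore apply to the downstream end as well.

\subsection{Flow force}
Differentiating in $q$ and using \eqref{height} shows that
\begin{equation}\label{flow force}
 \int_0^1\Big(\frac{m(w_q^2-w_z^2)}{J}+Nw^2\Big)dz+\nu w(q,1)^2
\end{equation}
is constant. Up to a factor and an additive constant this is the flow force. It vanishes for every wave.

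\subsection{Pressure formulation}
Let $P:=p-\mu\rho w$. This is the change in pressure along a streamline, in units of $F^2$. By Bernoulli's law, $m\ell/J=\Xi(z,\mu w,P)$, where
\begin{equation}\label{law}
 \Xi(z,a,P):=\sqrt{m\,(m-2P-2\rho a)} .
\end{equation}
We call $\Xi$ the \emph{law} of the fluid. For any function $f(z,a,P)$ and any pair $u=(w,P)$, set
\begin{equation}\label{def B}
 B[f]:=\Big(\ell f_P-f_P^\circ,\ \ -\big(fw_q/\ell\big)_q+\mu(\ell f_a-f_a^\circ)\Big).
\end{equation}
Here $f$ and its derivatives are evaluated at $(z,\mu w,P)$, and the superscript $\circ$ means evaluation at $(z,0,0)$. Since $\Xi_P=-m/\Xi$ and $\Xi_a=\rho\,\Xi_P$, problem \eqref{height} is equivalent to
\begin{equation}\label{operator}
 \F(\Xi,\mu,u):=(w_z,-P_z)+B[\Xi]=0,\qquad w|_{z=0}=0,\quad P|_{z=1}=0 .
\end{equation}
Indeed, the first component says that $J=m\ell/\Xi$, and the second is then the equation in \eqref{height}.

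No derivative of the data appears in \eqref{operator}, and $\F$ is affine in $\Xi$. A related weak formulation for rough densities is used in \cite{CW}.

\subsection{Function spaces and the operator equation}\label{sec spaces}
Fix $\gamma>0$. Let $X^0$ be the Hilbert space of pairs $(w,P)$ that satisfy the boundary conditions in \eqref{operator} and have
\[
 w\cosh\gamma q\in L^2_zH^3_q\cap H^1_zH^2_q,\qquad
 P\cosh\gamma q\in L^2_zH^2_q\cap H^1_zH^1_q .
\]
Let $Y^0$ consist of the pairs $(f_1,f_2)$ with $(f_1,f_2)\cosh\gamma q\in L^2_zH^2_q\times L^2_zH^1_q$. These are the spaces for solitary waves.

For bores, fix a smooth function $\chi(q)$ that equals $0$ for $q\le-1$ and $1$ for $q\ge1$. We obtain $X$ from $X^0$ by adding the pairs $\chi u_+$, where $u_+\in H^1(0,1)^2$ satisfies the boundary conditions. Likewise $Y:=Y^0\oplus\chi L^2(0,1)^2$.

The functions $w,w_q,P$ are bounded and H\"older continuous when $u\in X$. After subtracting their limits, they lie in a weighted version of the algebra $L^2_zH^2_q\cap L^\infty_zH^1_q$. Hence $\F$ is analytic from $X$ to $Y$, and from $X^0$ to $Y^0$, provided $\Xi$ is bounded, measurable in $z$, and holomorphic in $(a,P)$ near the values taken by $u$. For smooth data, Schauder theory shows that every nonzero solution in $X$ is a wave.

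\section{Linearized operators}\label{sec lin}

\subsection{Sturm--Liouville problems}
For a laminar flow $\bar w$, with $\bar J=1+\bar w_z$, consider
\begin{equation}\label{SL}
 -\Big(\frac{m\varphi_z}{\bar J^3}\Big)_z-N\varphi=\Lambda\frac{m\varphi}{\bar J},\qquad
 \varphi(0)=0,\qquad \Big(\frac{m\varphi_z}{\bar J^3}-\nu\varphi\Big)(1)=0 .
\end{equation}
The eigenvalues $\Lambda_0<\Lambda_1<\cdots$ are simple, and the eigenfunctions satisfy $\varphi_j'(0)\ne0$. The flow is supercritical if $\Lambda_0>0$, subcritical if $\Lambda_0<0$, and resonant if some $\Lambda_j$ vanishes. For $\bar w=0$, each $\Lambda_j$ decreases strictly from a positive value to $-\infty$ as $\mu$ increases from $0$. The speed $F_j$ is defined by $\Lambda_j=0$.

A negative eigenvalue $\Lambda_j=-k_j^2$ gives two solutions $e^{\pm ik_jq}\varphi_j$ of the linearized problem. A zero eigenvalue gives $\varphi_j$ and $q\varphi_j$. We call these the \emph{neutral modes}.

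For a wave, let $n_-$ and $n_+$ be the numbers of nonpositive eigenvalues upstream and downstream. For a solitary wave we write $n$ for their common value. Then $n=0$ if $F>\Fcr$, $n=1$ if $F_1<F\le\Fcr$, and $n\ge2$ if $F\le F_1$.

\begin{lemma}[Behavior at infinity]\label{tails}
Let $w$ be a smooth solution of \eqref{height} with bounded derivatives and $\inf J>0$. Suppose that it converges to a laminar flow $\bar w\not\equiv w$ at one end.
\begin{enumerate}[label=\rm(\alph*)]
\item If $\bar w$ is not resonant, then the convergence is exponential.
\item If the convergence is exponential, then
\[
 w-\bar w=b\,e^{-\kappa|q|}\varphi_j+O\big(e^{-(\kappa+\beta)|q|}\big)
\]
at that end, together with derivatives. Here $b\neq0$, $\beta>0$, and $\kappa^2=\Lambda_j>0$ for some $j$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app proofs}. We call $\gamma$ \emph{admissible} for a wave if $2\gamma<\sqrt{\Lambda_j}$ for every positive eigenvalue at either end. The wave then belongs to $X$.

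\subsection{Fredholm properties}\label{sec fred}
Linearizing \eqref{height} at a wave gives the symmetric form
\[
 Q(v,\phi):=\iint_R\big(A\nabla v\cdot\nabla\phi-Nv\phi\big)-\nu\int_{z=1}v\phi\,dq,\qquad
 A:=\frac m{J^3}\begin{pmatrix}J^2&-Jw_q\\-Jw_q&\ell^2\end{pmatrix}.
\]
The variation of $P$ that accompanies a variation $v$ of $w$ is $Y_v:=(A\nabla v)_2-\mu\rho v$.

Let $L:=\F_u$. The first component of $L(v,\dot P)=(f_1,f_2)$ says that $\dot P=Y_v-A^{22}f_1$. Substituting this into the second gives
\begin{equation}\label{weak}
 Q(v,\phi)=\langle f,\phi\rangle:=\iint_R\big(f_1Y_\phi+f_2\phi\big)
\end{equation}
for all test functions $\phi$ satisfying the Dirichlet conditions. Conversely, \eqref{weak} implies $L(v,\dot P)=f$.

\begin{lemma}[A priori estimate]\label{estimate}
Let $A$ be symmetric and uniformly elliptic, and let $A$, $A_q$, $A_{qq}$, and $N(z)$ be bounded and measurable. Suppose that $A$ converges uniformly to diagonal matrices $A^\pm(z)$ as $q\to\pm\infty$. Suppose also that $\gamma^2$ is not an eigenvalue of either limiting Sturm--Liouville problem. Then
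\[
 \|(v,\dot P)\|_{X^0}\le C\big(\|L(v,\dot P)\|_{Y^0}+\|v\|_{L^2(|q|<C)}\big).
\]
The constant depends only on the bounds on the coefficients, the rate of convergence, and the distance from $\gamma^2$ to the two spectra.
\end{lemma}

This is also proved in Appendix~\ref{app proofs}.

Now fix a wave and an admissible $\gamma$. Let $\K$ be the space of solutions $Z$ of $Q(Z,\cdot)=0$ with $Z/\cosh\gamma q\in H^1(R)$. Let $\K_0$ be the subspace on which $Z\cosh\gamma q\in H^1(R)$. It contains $w_q$. By separation of variables, each $Z\in\K$ is a combination of neutral modes at each end, up to an error $O(e^{-\gamma|q|})$. It belongs to $\K_0$ exactly when all the coefficients vanish.

\begin{lemma}[Fredholm index]\label{fredholm}
The operator $L\colon X^0\to Y^0$ is Fredholm. Its kernel is $\{(Z,Y_Z):Z\in\K_0\}$, its range is $\{f:\langle f,Z\rangle=0\text{ for all }Z\in\K\}$, and
\[
 \dim\K-\dim\K_0=n_-+n_+ .
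\]
As a map $X\to Y$ it has the same index, $-(n_-+n_+)$. At an even solitary wave, its restriction to even functions has index $-n$.
\end{lemma}

\begin{proof}
The $H^1$ estimate in the proof of Lemma~\ref{estimate} holds both for the weight $\cosh\gamma q$ and for its reciprocal. Since $Q$ is symmetric, the two weighted problems are Fredholm and adjoint to each other. Together with regularity in $q$, this identifies the kernel and the range. The index is $\dim\K_0-\dim\K$.

Enlarge $X^0$ by the $2(n_-+n_+)$ neutral modes, each cut off to its own end. This raises the index by $2(n_-+n_+)$. Any solution of \eqref{weak} with $f\in Y^0$ and $v/\cosh\gamma q\in H^1$ lies in the enlarged space. So the enlarged operator has kernel $\K$ and cokernel $\K_0$. Comparing indices gives the formula. For even functions only $2n$ modes are added, and the same argument applies.

Finally, $L\colon X\to Y$ is triangular. The additional diagonal block is the laminar operator $L_+$, a two-point boundary value problem of index $0$.
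\end{proof}

The kernel of $L_+$ is one-dimensional if the downstream flow is resonant, and trivial otherwise.

\section{Qualitative properties}\label{sec qual}

\subsection{Supercritical flows}
Laminar flows solve $w_z=t(z,p)$ and $p_z=-Nw$, where
\[
 t(z,p):=(1-2p/m)^{-1/2}-1\ge p/m,
\]
with equality only at $p=0$. This convexity is all that we need.

\begin{proof}[Proof of Proposition~\ref{prop super}]
Let $F>\Fcr$, and let $w$ be a solitary wave or a laminar flow. We first show that $w\ge0$. Solve
\[
 \Phi_z=\Pi/m,\qquad \Pi_z=-(N+\varepsilon)\Phi,\qquad(\Phi,\Pi)(0)=(\varepsilon,1).
\]
By Theorem~\ref{quoted CWW}(i), for small $\varepsilon>0$ we have $\Phi,\Pi>0$ and $\Pi(1)>\nu\Phi(1)$. For $\lambda>0$ put
\[
 w^\lambda(z):=-\lambda\varepsilon+\int_0^zt(s,-\lambda\Pi(s))\,ds .
\]
Then $-\lambda\Phi\le w^\lambda<0$, and the function $p$ associated with $w^\lambda$ is $p^\lambda=-\lambda\Pi$. It follows that
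\begin{equation}\label{sub}
 p^\lambda_z+Nw^\lambda>0\ \text{ on }[0,1],\qquad p^\lambda<\nu w^\lambda\ \text{ at }z=1 .
\end{equation}
As $\lambda$ increases from $0$ to $\infty$, $w^\lambda$ decreases from $0$ to $-\infty$, uniformly in $z$.

If $w$ is negative somewhere, then some $w^\lambda$ touches $w$ from below at a finite point. This point is not on the bed. At an interior touching point, ellipticity and the first inequality in \eqref{sub} contradict \eqref{height}. At a touching point on the surface, $w_q=0$ and $w_z\le w^\lambda_z$. Then $p\le p^\lambda<\nu w$, which is again a contradiction. So $w\ge0$.

For a solitary wave, the strong maximum principle and the Hopf lemma now give $w>0$ for $0<z\le1$. Theorem~\ref{quoted CWW}(iii) shows that it is symmetric and monotone. For a bore with $F>\Fcr$ we get $w_+\ge0$, contrary to Theorem~\ref{quoted CWW}(ii).

If $F=\Fcr$, take $\varepsilon=0$. Then $\Pi>0$ and $\Pi(1)=\nu\Phi(1)$. For any laminar flow $w_+$,
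\[
 0=\big[w_+\Pi-\Phi p_+\big]_0^1=\int_0^1\big(t(z,p_+)-p_+/m\big)\Pi\,dz .
\]
Hence $p_+\equiv0$ and $w_+\equiv0$. So the upstream state of a bore is subcritical. Exchanging the two ends completes the proof.
\end{proof}

\subsection{Persistence under layering}\label{sec layer}
We treat two classes of data at once. Let $\mathscr D$ be either the set of smooth positive $\rho$, with $U$ fixed, or the set of smooth positive pairs $(\rho,U)$. No monotonicity is required in $\mathscr D$, and the stable data form an open subset of it. Write $\Xi_d$ for the law \eqref{law} of $d\in\mathscr D$. A \emph{shift} of $d$ is obtained by adding constants to its free components.

A subset of $\mathscr D$ is \emph{thin} if it is contained in countably many sets of the form $\{d\in V:\Psi(d)=0\}$. Here $V\subset\mathscr D$ is a ball for the supremum norm, and $\Psi$ is continuous, analytic along segments, and not identically zero. Such a $\Psi$ cannot vanish on a nonempty open set of the $C^\infty$ topology. Thin sets are therefore meager.

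We pose the problem in $X$ for a bore and in $X^0$ for a solitary wave. For an even solitary wave we may also use the even subspace of $X^0$. In each case $\gamma$ is rational and admissible.

\begin{proposition}[Layering]\label{layering}
There is a thin set $\mathscr N\subset\mathscr D$ with the following property. Let $d\notin\mathscr N$ be stable, and let $(\mu,u)$ be a wave for $d$, in any of these spaces. Then
\begin{equation}\label{in range}
 B\big[g(z)(\Xi_{d'}-\Xi_d)\big]\in\ran(\F_u,\F_\mu)
\end{equation}
for every $g\in L^\infty(0,1)$ and every sufficiently small shift $d'$ of $d$.
\end{proposition}

\begin{proof}
There are countably many choices of space, and for each of them the waves $(d,\mu,u)$ form a separable metric space. It is therefore enough to work near one wave $(d_0,\mu_0,u_0)$.

\emph{Step 1: reduction to finite dimensions.} Put
\[
 \mathcal O_z:=\big\{(a,P)\in\C^2:|a|,|P|<M,\ \operatorname{Re}(m_0-2P-2\rho_0a)>1/M\big\}.
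\]
For large $M$, these convex sets contain the values of $(\mu_0w_0,P_0)(\cdot,z)$ with a uniform margin. Let $\mathscr B$ be the Banach space of bounded functions $\Xi(z,a,P)$ that are measurable in $z$ and holomorphic on $\mathcal O_z$. The map $d\mapsto\Xi_d\in\mathscr B$ is analytic in the supremum norm near $d_0$.

Write $\Xi_i\rightharpoonup\Xi$ if the sequence is bounded in $\mathscr B$ and converges weak-$*$ in $z$ for each fixed $(a,P)$. Call a function $\Theta(\Xi,x)$ \emph{regular} if it has three properties:
\begin{itemize}
\item it is holomorphic and bounded on the product of a ball in $\mathscr B$ and a polydisc in $\C^k$;
\item it is real for real arguments;
\item $\Theta(\Xi_i,x)\to\Theta(\Xi,x)$ whenever $\Xi_i\rightharpoonup\Xi$ within the ball.
\end{itemize}
By Montel's theorem, this convergence is locally uniform in $x$. So, after shrinking domains, regularity is preserved by differentiation in $x$, by substitution in $x$, and by solving for a component of $x$ with the implicit function theorem.

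By Lemma~\ref{fredholm}, we can choose $f^1,\dots,f^l$ spanning a complement of $\ran L$. We can also choose a linear map $\lambda(\mu,u)\in\R^k$ consisting of $\mu$ and coordinates on $\ker L$. The implicit function theorem solves
\begin{equation}\label{bordered}
 \F(\Xi,\mu,u)=\sum_j\Theta_jf^j,\qquad\lambda(\mu,u)=x
\end{equation}
for $(\mu,u,\Theta)$ as a holomorphic function of $(\Xi,x)$. The solution is unique in a small closed ball. Solutions of \eqref{operator} near $(\mu_0,u_0)$ correspond to zeros of $\Theta$.

We claim that $\Theta$ is regular. Let $\Xi_i\rightharpoonup\Xi$. Along a subsequence, the solutions $u_i$ converge weakly, and $w_i,\partial_qw_i,P_i$ converge locally uniformly. By Cauchy's estimates, $\Xi_i$ and its first derivatives are equicontinuous in $(a,P)$ and converge weak-$*$ in $z$. We can therefore pass to the limit in \eqref{bordered} in the sense of distributions. The limit lies in the same closed ball, so uniqueness proves the claim.

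\emph{Step 2: sections.} We show that every regular $\Theta$ has a thin set $\mathscr N$ with the following property.

\smallskip
\noindent($*$) \emph{If $d\notin\mathscr N$, $x$ is real, and $\Theta(\Xi_d,x)=0$, then there is a regular function $\xi(\Xi)$ with $\xi(\Xi_d)=x$ such that $\Theta(\Xi_{\tilde d},\xi(\Xi_{\tilde d}))=0$ for all $\tilde d\in\mathscr D$ uniformly close to $d$.}
\smallskip

We use induction on $k$. Cover the relevant data by countably many balls $V$, and fix one of them. If $\Theta(\Xi_d,x)=0$ for all $d\in V$ and all $x$, take $\xi$ constant. Otherwise there are a component $\Theta_j$ and a real $x^1$ such that $d\mapsto\Theta_j(\Xi_d,x^1)$ is not identically zero on $V$. Put its zero set into $\mathscr N$. This settles the case $k=0$.

Let $k\ge1$. At any remaining zero $(d,x)$, the function $\Theta_j(\Xi_d,\cdot)$ vanishes to finite order. So for some multi-index $\alpha$ and some $i$,
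\[
 \partial_x^\alpha\Theta_j=0\ne\partial_{x_i}\partial_x^\alpha\Theta_j\qquad\text{at }(\Xi_d,x).
\]
By the implicit function theorem and separability, the points where this happens lie on countably many regular graphs $x_i=\theta(\Xi,x')$, where $x'\in\C^{k-1}$ denotes the other components. Apply the induction hypothesis to the restriction of $\Theta$ to each graph, and add the resulting thin sets to $\mathscr N$. This proves ($*$).

\emph{Step 3: layering.} Let $d\notin\mathscr N$, let $x=\lambda(\mu,u)$, and take $\xi$ from ($*$). By linearity we may assume that $0\le g\le1$. For $s\in[0,1]$, choose finite unions of intervals $E_i$ whose indicator functions converge weak-$*$ to $sg$. Then choose smooth functions $0\le\theta_i\le1$ that agree with these indicators outside sets of measure tending to zero.

The data $d_i:=d+\theta_i(d'-d)$ are smooth and uniformly close to $d$. In general they are not stably stratified, but ($*$) applies to them. Moreover,
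\[
 \Xi_{d_i}\rightharpoonup\Xi^s:=\Xi_d+sg(\Xi_{d'}-\Xi_d).
\]
By regularity, $\Theta(\Xi^s,\xi(\Xi^s))=0$. We thus obtain an analytic curve of solutions of $\F(\Xi^s,\mu^s,u^s)=0$ starting at $(\mu,u)$. Differentiating at $s=0$ gives \eqref{in range}.
\end{proof}

From now on let $d\notin\mathscr N$ be stable. Consider a functional that vanishes on $\ran(\F_u,\F_\mu)$. By Lemma~\ref{fredholm}, its restriction to $Y^0$ is $\langle\cdot,Z\rangle$ for some $Z\in\K$. We call such a $Z$ \emph{annihilating}. In the even subspace, $Z$ is taken to be even.

Each streamline traces a plane curve
\[
 \Gamma_z(q):=(\mu w,P)(q,z).
\]
Its endpoints are the origin and, for a bore, the downstream value. For $f(a,P)$ vanishing near the endpoints, define
\begin{equation}\label{def T}
 T_z(f):=\int_\R\Big(\ell\,(\mu f_aZ+f_PY_Z)+f\,\frac{w_qZ_q}{\ell}\Big)dq ,
\end{equation}
where $f$ is evaluated along $\Gamma_z$. This is the first variation of $\int f\,\ell\,dq$ in the direction $Z$. We also set
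\[
 S:=U^2-2a-2P/\rho,\qquad\tau:=P/S .
\]
Along $\Gamma_z$, the quantity $S$ is the square of the fluid speed in units of $F$, so it is positive.

\begin{corollary}\label{tests}
Let $Z$ be annihilating. For almost every $z$, we have $T_z(f)=0$ in each of the following cases.
\begin{enumerate}[label=\rm(\alph*)]
\item $f=\sqrt S\,G(\tau)$, where $G$ is smooth and vanishes near the values of $\tau$ at the endpoints.
\item Both $\rho$ and $U$ are free in $\mathscr D$, and $f$ is any smooth function vanishing near the endpoints.
\end{enumerate}
\end{corollary}

\begin{proof}
Applying the functional to $B[g(z)f]$ gives an expression $\int g(z)T_z(f)\,dz$. Here $T_z$ is a distribution of order at most two in $(a,P)$, supported on the closure of $\Gamma_z$. It is given by \eqref{def T} away from the endpoints. Apply \eqref{in range} to a countable dense set of shifts. For almost every $z$, we find that $T_z(\Xi_{d'})$ equals a constant $C$ for all small shifts $d'$.

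(a) Shift $\rho$ to $\rho'$, keep $U$ fixed, and put $\varepsilon:=2/\rho-2/\rho'$. Then $\Xi_{d'}=U\rho'\sqrt{S+\varepsilon P}$, so
\[
 T_z\big(\sqrt{S+\varepsilon P}\big)=\frac CU\Big(\frac1\rho-\frac\varepsilon2\Big).
\]
The right side is affine in $\varepsilon$. Differentiating gives $T_z(\sqrt S\,\tau^j)=0$ for all $j\ge2$. Since $G$ vanishes near $0$, it is a $C^2$ limit of linear combinations of these powers.

(b) Now $(\rho',m')$ ranges over an open set. The distribution $\tilde T(f):=T_z(f)+Cf_P(0,0)$ annihilates $\sqrt{m'-2P-2\rho'a}$ for all these values. Differentiating in $\rho'$ and $m'$ shows that it annihilates $\sqrt S$ times any polynomial in $a/S$ and $1/S$. These two functions are coordinates on $\{S>0\}$. Hence $\tilde T=0$.
\end{proof}

\subsection{Generic densities}
We now choose test functions that detect the neutral modes of $Z$. All spaces are complexified in this subsection. We call the modes $e^{ik_j|q|}\varphi_j$ \emph{outgoing} and the modes $e^{-ik_j|q|}\varphi_j$ \emph{incoming}.

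\begin{lemma}\label{ripples}
\begin{enumerate}[label=\rm(\alph*)]
\item For a bore, every annihilating $Z$ lies in $\K_0$.
\item For a solitary wave in $X^0$ with nonresonant $F$, the annihilating $Z$ span a space of dimension at most $n$ modulo $\K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
At an end state, the variation of $\tau$ produced by an eigenfunction $\varphi_j$ is nonzero at $z=0$. Indeed, there $w=\varphi_j=0$ and $\varphi_j'\ne0$. The variation is therefore nonzero for small $z$. For a bore we also have $P_+(0)\ne0$, by uniqueness for the laminar initial value problem. So the two limits of $\tau$ differ for small $z$.

Fix such a $z>0$ for which Corollary~\ref{tests}(a) holds for a basis of the annihilating functions. By Lemma~\ref{tails}, at each end
\[
 \tau-\bar\tau=b\,e^{-\kappa|q|}\big(1+O(e^{-\beta|q|})\big),\qquad b\ne0,
\]
where $\bar\tau$, $b$, and $\kappa$ depend on the end. The variation $\dot\tau$ of $\tau$ in the direction $Z$ is, up to an exponentially small error, a combination $\dot\tau^\infty$ of the functions $e^{\pm ik_jq}$. At a resonant end, $1$ and $q$ also appear. Each coefficient is a fixed nonzero multiple of the corresponding coefficient of $Z$.

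Let $\psi$ be smooth, odd, and supported in $\{1\le|x|\le2\}$. Fix one of the limits $\bar\tau$, and take $G(\tau)=c\,\psi((\tau-\bar\tau)/c)$ with $c>0$ small. Since $G=O(c)$ and the integrand is supported where $|q|=O(\log\frac1c)$, Corollary~\ref{tests}(a) gives
\[
 \int_\R\psi'\Big(\frac{\tau-\bar\tau}c\Big)\,\dot\tau\,\ell\sqrt S\,dq\longrightarrow0\qquad\text{as }c\to0 .
\]
The first factor is bounded and tends to zero pointwise. So bounded sets of $q$ contribute nothing in the limit. Only the ends at which $\tau\to\bar\tau$ remain, and there $|q|=\kappa^{-1}\log\frac1c+O(1)$ on the support. Substituting $x=|b|e^{-\kappa|q|}/c$, we obtain
\begin{equation}\label{mellin}
 \sum_{\text{these ends}}C_{\mathrm{end}}\int_1^2\psi'(x)\,\dot\tau^\infty\Big|_{|q|=\kappa^{-1}\log\frac{|b|}{cx}}\ \frac{dx}x\longrightarrow0,
\end{equation}
with constants $C_{\mathrm{end}}>0$.

Choose $\psi$ concentrated near a pair of points, so that $\int_1^2\psi'(x)x^{-1-i\omega}dx\ne0$ for $\omega=0$ and for each of the finitely many $\omega=\pm k_j/\kappa$. Then a mode $e^{\pm ik_j|q|}$ contributes a nonzero multiple of $c^{\mp ik_j/\kappa}$ to \eqref{mellin}. The resonant modes contribute an affine function of $\log c$, which vanishes only if both of their coefficients do. A finite sum of terms of these types can tend to zero only if it vanishes identically.

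For a bore, each end appears alone in \eqref{mellin}. All the coefficients of $Z$ therefore vanish, which proves (a).

For a solitary wave both ends appear. The outgoing modes give powers $c^{-i\omega}$ with $\omega>0$, and these are distinct at a given end. Suppose that the $n$ outgoing coefficients of $Z$ at $-\infty$ vanish. Then so do those at $+\infty$. The flux $\operatorname{Im}\int_0^1\bar Z(A\nabla Z)_1\,dz$ does not depend on $q$. With normalized eigenfunctions, this says that the sum of $k_j|\text{coefficient}|^2$ over all outgoing modes equals the same sum over all incoming modes. So the incoming coefficients vanish too, and $Z\in\K_0$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm density}]
(a) Suppose that there is a bore. Let $e=1$ if its downstream state is resonant, and $e=0$ otherwise. By Proposition~\ref{prop super}, $\Lambda_0<0$ at both ends, so $n_-+n_+\ge2+e$.

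A function $Z\in\K$ extends to a functional on $Y$ that annihilates $\ran L$ exactly when $\langle L(\chi u_+),Z\rangle=0$ for all $u_+\in\ker L_+$. This imposes at most $e$ conditions. Annihilating $\F_\mu$ imposes at most one more. So the annihilating functions have codimension at most $1+e$ in $\K$. By Lemma~\ref{ripples}(a) they lie in $\K_0$, which has codimension at least $2+e$ by Lemma~\ref{fredholm}. This is a contradiction.

(b) The resonant speeds are countable, so consider a solitary wave with nonresonant $F<\Fcr$. The annihilating functions have codimension at most $1$ in $\K$, and $\dim\K/\K_0=2n$. Lemma~\ref{ripples}(b) gives $2n-1\le n$. Hence $n=1$, that is, $F>F_1$. It also shows that not every $Z\in\K$ is annihilating. Therefore
\begin{equation}\label{rigid speed}
 \F_\mu\notin\ran L .
\end{equation}

The nearby solutions $(\mu,u)$ for the same data are solitary waves with $n=1$, and $\gamma$ remains admissible for them. So \eqref{rigid speed} holds at each of them. By \eqref{bordered} they form a finite-dimensional real-analytic set, which is a countable union of connected analytic manifolds. A tangent vector to one of these satisfies $L\dot u+\dot\mu\F_\mu=0$, and so has $\dot\mu=0$. Thus $\mu$ takes only countably many values near the given wave. Separability completes the proof.
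\end{proof}

\subsection{Symmetry}
Now let both $\rho$ and $U$ be free. Corollary~\ref{tests}(b) allows us to localize near any point of $\Gamma_z$. The next lemma provides a point through which the curve passes only once. It holds for all smooth data.

\begin{lemma}[Simple points]\label{simple}
Let $w$ be a solitary wave, translated so as to be even if it is symmetric. For almost every $z$ there is a $q_*$ with $\Gamma_z(q_*)\ne0$ and $\Gamma_z'(q_*)\ne0$ such that $\Gamma_z$ takes the value $\Gamma_z(q_*)$ nowhere else, except at $-q_*$ when $w$ is even.
\end{lemma}

\begin{proof}
The function $w_q$ is a nontrivial solution of a linear elliptic equation. By Theorem~\ref{quoted UC}, its zero set is a smooth curve away from a discrete set. By Sard's theorem, for almost every $z$ all zeros of $w_q(\cdot,z)$ have $w_{qq}\ne0$. Such zeros lie on countably many smooth graphs $q=q_i(z)$. With $M_i(z):=w(q_i(z),z)$, we have
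\begin{equation}\label{ridge}
 q_i'=-\frac{w_{qz}}{w_{qq}},\qquad M_i'=w_z,\qquad M_i''=w_{zz}-\frac{w_{qz}^2}{w_{qq}} .
\end{equation}

Fix $i$, $j$, and a sign. We claim that there are only countably many $z$ such that
\begin{equation}\label{match}
 M_i(z)=M_j(z),\qquad q_i'(z)=\pm q_j'(z),
\end{equation}
and yet the map $q\mapsto q_j(z)\pm(q-q_i(z))$ is not a symmetry of $w$. If not, this set contains an accumulation point $z_0$, and both identities in \eqref{match} hold to infinite order there. Then $w$ and $w(q_j(z_0)\pm(q-q_i(z_0)),z)$ solve the same elliptic equation. Their Cauchy data on the curve $q=q_i(z)$ agree to infinite order at $z_0$. So their difference vanishes to infinite order at that point, and by Theorem~\ref{quoted UC} it vanishes identically. This contradiction proves the claim.

Since $w$ decays, it has no translation symmetry and at most one axis of reflection. Discard the exceptional $z$ found so far. Discard also the countably many $z$ at which $M_i=M_j$ but $(M_i',M_i'')\ne(M_j',M_j'')$. Finally, discard those $z$ with $w(\cdot,z)\equiv0$; they are isolated, by unique continuation.

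For any remaining $z$, the function $w(\cdot,z)$ has a nonzero global extremum $M$, attained at finitely many points. Values close to $M$ are taken only near these points. If $w$ is even and $q=0$ is the only such point, then any small $q_*>0$ will do.

Otherwise choose one of the points, $q_i$, that is not on an axis of symmetry. The claim with $j=i$ and the minus sign gives $q_i'\ne0$. Hence $P_q=mw_{qz}/J^3\ne0$ there. Near $q_i$ the curve is therefore a graph
\begin{equation}\label{parabola}
 w-M=\frac{J^6w_{qq}}{2m^2w_{qz}^2}\,(P-P_i)^2+o\big((P-P_i)^2\big).
\end{equation}

Let $q_j$ be another of the points, not the mirror image of $q_i$. It has the same $w_z$, and so the same $J$ and the same $P=P_i$. If $q_j$ is on the axis, then $P-P_i=O(|w-M|)$ near it. If not, we get a second graph of the form \eqref{parabola}.

The two leading coefficients are different. Otherwise $w_{qz}^2/w_{qq}$ would agree at the two points, and so would $w_{zz}$, by \eqref{ridge}. At a zero of $w_q$, equation \eqref{height} expresses $J^2w_{qq}+w_{zz}$ in terms of $z$, $w$, and $w_z$. So $w_{qq}$ would agree as well, and \eqref{match} would hold for one of the signs. This has been excluded.

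In either case, the arcs near $q_i$ and near $q_j$ meet only at their common vertex. Any $q_*\ne q_i$ close enough to $q_i$ will do.
\end{proof}

\begin{lemma}\label{annihilator}
For a solitary wave that is not symmetric, every annihilating $Z$ is a multiple of $w_q$. For an even solitary wave, posed in the even subspace, every annihilating $Z$ is zero.
\end{lemma}

\begin{proof}
Choose $z$ for which both Corollary~\ref{tests}(b) and Lemma~\ref{simple} hold. Let $f$ be supported in a small neighborhood of $\Gamma_z(q_*)$. Then only a short interval $I$ around $q_*$ contributes to \eqref{def T}. In the even case, $-I$ contributes the same amount again.

First let $f$ vanish on the arc $\Gamma_z(I)$, with arbitrary normal derivative. This shows that $(Z,Y_Z)=c(q)(w_q,P_q)$ on $I\times\{z\}$ for some smooth $c$. For general $f$, integration by parts and $\ell_q=w_qw_{qq}/\ell$ now give
\[
 0=\int_I\Big(\ell c\,\partial_q(f\circ\Gamma_z)+f\,\frac{w_q(cw_q)_q}{\ell}\Big)dq=-\int_I\frac{fc_q}{\ell}\,dq .
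\]
So $c$ is constant near $q_*$. Since $P_q=Y_{w_q}$, the solution $Z-cw_q$ has zero Cauchy data on a segment. By Theorem~\ref{quoted UC}, $Z=cw_q$. If $Z$ and $w$ are both even, this forces $Z=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm joint}]
Part (a) is proved exactly as in Theorem~\ref{thm density}.

Suppose that a solitary wave is not symmetric. By Proposition~\ref{prop super}, $n\ge1$. Since $w_q\in\K_0$, Lemma~\ref{fredholm} gives $\dim\K\ge2n+1\ge3$. The annihilating functions then span a space of dimension at least two, contrary to Lemma~\ref{annihilator}. This proves (b).

We may now work in the even subspace. By Lemma~\ref{annihilator}, the operator $(\F_u,\F_\mu)$ is surjective at every solitary wave. Its index is $1-n$, so $n\le1$, that is, $F>F_1$. If $n=1$ the operator is invertible. The wave is then isolated, and by separability there are only countably many such waves. If $n=0$ the kernel is one-dimensional, and the analytic implicit function theorem gives a curve. This proves (c) and (d).
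\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm lid}]
Section~\ref{sec lin} and Lemmas~\ref{ripples}--\ref{annihilator} hold for either condition at $z=1$, as do Proposition~\ref{layering} and Corollary~\ref{tests}. The free surface was used only through Proposition~\ref{prop super}. For solitary waves, that proposition served only to ensure that an asymmetric wave has $n\ge1$. This holds whenever $F\le\Fcr$.
\end{proof}

\section{Existence theory}\label{sec exist}

We construct the bore on water of depth $2$ and rescale at the end. It is convenient to regard $(m,N,\nu)$ as the data and $u=(w,p)$ as the unknown. The equations are
\begin{equation}\label{p system}
 w_z+1-\frac{\ell m}{\Xi}=0,\qquad p_z+\Big(\frac{\Xi w_q}\ell\Big)_q+Nw=0,\qquad\Xi=\sqrt{m(m-2p)},
\end{equation}
with $w=0$ on the bed and $p=\nu w$ on the surface. For Lipschitz $\rho$, this differs from \eqref{operator} by invertible linear changes of the unknowns and the equations. We define $X$ and $Y$ as before. The linearization of \eqref{p system} is again governed by the form $Q$, so Section~\ref{sec fred} applies to it.

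\subsection{Bores in a channel}
We first take $0<z<1$, $m=1$, and rigid walls. In physical variables, the displacement $\zeta(x,y)=w(x,y-\zeta)$ solves the Dubreil-Jacotin--Long equation
\begin{equation}\label{DJL}
 \Delta\zeta+N(y-\zeta)\,\zeta=0\ \text{ for }0<y<1,\qquad\zeta|_{y=0,1}=0 .
\end{equation}
There is no stagnation if $\sup\zeta_y<1$. On the lid, $p=\zeta_y-\frac12\zeta_y^2$.

\begin{lemma}\label{channel}
There are $k>0$ and $\gamma\in(0,\frac12)$, polynomials $N_t$ depending affinely on $t\in\R^3$, and a bore $(w,p)$ in the channel for $N=N_0$, with the following properties.
\begin{enumerate}[label=\rm(\roman*)]
\item $N_0>0$ on $[0,1]$, $\max w_+>\frac14$, both end states are supercritical, and $\gamma$ is admissible.
\item $\displaystyle\int_\R p_q(q,1)e^{-ikq}\,dq=0$.
\item Suppose that $(\dot w,\dot p,\dot t)\in X\times\R^3$ solves the linearized equations and that $\dot p$ satisfies {\rm(ii)}. Then it is a multiple of $(w_q,p_q,0)$.
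\end{enumerate}
\end{lemma}

\begin{proof}
We take $N=\pi^2+\delta r$, with $r$ a polynomial and $\delta>0$ small. As in \cite{BK,GY}, nearly uniform stratification makes waves of finite amplitude long. To leading order, $\zeta=a(\xi)\sin\pi y$ with $\xi=\sqrt\delta\,x$, where
\begin{equation}\label{model}
 a''=f(a),\qquad f(a):=-2a\int_0^1r(y-a\sin\pi y)\sin^2\pi y\,dy .
\end{equation}
The map $r\mapsto f(a)/a$ is linear and preserves the degree. So every polynomial $f$ with $f(0)=0$ occurs. To the same order, the pressure on the lid is $-\pi b(a)$, where $b(a):=a+\frac\pi2a^2$.

\emph{Step 1: the model problem.} Let $a_+:=\frac3{10}<\frac1\pi$, and define $a_*$, increasing from $0$ to $a_+$, by
\[
 b(a_*)=\tfrac14b(a_+)\big(2+\tanh(\xi-1)+\tanh(\xi+1)\big).
\]
Near $\xi=\mp\infty$, $a_*$ is an analytic function of $e^{\pm2\xi}$ with nonzero linear term. Hence $a_*''=f_*(a_*)$ for a smooth function $f_*$ with $f_*(0)=0$ and $f_*'(0)=f_*'(a_+)=4$.

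For $\theta\in\{\frac12,1\}$, let $\mathcal C_\theta$ be the space of continuous functions that tend to $0$ at $-\infty$ and to a limit at $+\infty$, both at the rate $e^{-\theta|\xi|}$. Let $\mathcal C^2_\theta$ be the corresponding space with two derivatives. Put $K:=\pi/2$ and
\[
 I(h):=\int_\R h'e^{-iK\xi}\,d\xi .
\]
After an integration by parts, $I$ is bounded on $\mathcal C_\theta$. The Fourier transform of $b(a_*)'$ contains the factor $\cos K$, so $I(b(a_*))=0$.

Consider the map
\[
 \mathscr G(a,f):=\big(a''-f(a),\ I(b(a))\big)\in\mathcal C_\theta\times\C,\qquad a\in\mathcal C^2_\theta .
\]
The operator $\partial_\xi^2-f_*'(a_*)$ has index $0$, and its kernel is spanned by $a_*'$. Also $I(b(a_*)')=iKI(b(a_*))=0$. So $\mathscr G_a(a_*,f_*)$ has the same kernel, and its cokernel has real dimension three.

Variations of $f$ fill this cokernel. Indeed, any right side in $\mathcal C_\theta$ becomes solvable after adding a compactly supported function. We can then give $I(b'(a_*)\dot a)$ any prescribed value by a compactly supported change in $\dot a$. The resulting error in the first component is smooth and compactly supported. Since $a_*'>0$, it has the form $\dot f(a_*)$ with $\dot f\in C_c^\infty(0,a_+)$.

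By density, three polynomials $g_1,g_2,g_3$ vanishing at $0$ already fill the cokernel. Now approximate $f_*$ in $C^3$ by a polynomial vanishing at $0$, and apply the implicit function theorem. We obtain a polynomial $f$ and a function $a$ near $a_*$ with $\mathscr G(a,f)=0$. For both values of $\theta$, the derivative of $(a,t)\mapsto\mathscr G(a,f+t\cdot g)$ there is surjective with one-dimensional kernel. Let $r_t$ be the polynomial that corresponds to $f+t\cdot g$.

\emph{Step 2: the full equation.} Write $\zeta=a(\xi)\sin\pi y+\zeta^\perp$, with $\zeta^\perp$ orthogonal to $\sin\pi y$ for each $x$. For $N=\pi^2+\delta r_t$, equation \eqref{DJL} becomes
\begin{equation}\label{split}
 a''=-2\int_0^1r_t(y-\zeta)\,\zeta\sin\pi y\,dy,\qquad
 \zeta^\perp=\delta\,\mathcal G\big[r_t(y-\zeta)\zeta\big].
\end{equation}
Here $\mathcal G$ projects off $\sin\pi y$ and then inverts $-\Delta-\pi^2$. The kernels of $\mathcal G$ and $\nabla\mathcal G$ are locally integrable and decay in $x$ at the rate $\sqrt3\,\pi$. So these operators are bounded on the analogue of $\mathcal C_\theta$ on the strip, uniformly for $\delta\le1$.

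Append to \eqref{split} the equation $I(p|_{y=1})=0$, and use the unknowns $(a,\zeta^\perp,t)$ with $\zeta^\perp,\zeta^\perp_y\in\mathcal C_\theta$. This system differs by $O(\delta)$, in the $C^1$ sense, from its version at $\delta=0$. That version is the model problem together with $\zeta^\perp=0$. So for small $\delta$ there is a solution with $\theta=1$. Its linearization has a one-dimensional kernel for $\theta=\frac12$. This kernel contains the translation mode, and is therefore spanned by it.

Shift $t$ so that the solution has $t=0$, and set $k:=K\sqrt\delta$ and $\gamma:=\frac12\sqrt\delta$. Since $\pi a_+<1$, there is no stagnation. At either end, the lowest eigenvalue is $\delta$ times a number close to $4$. This gives (i), and (ii) holds by construction. A variation $\dot w$ in $X$ corresponds to the variation $\dot\zeta=(1-\zeta_y)\dot w$ in $\mathcal C_{1/2}$, which gives (iii).
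\end{proof}

\subsection{Freeing the surface}
Let $c:=1/(k\tanh k)$. For small $\sigma>0$, we place a fast homogeneous layer above the channel:
\begin{equation}\label{two layer}
 (m,N)=\begin{cases}(1,\ N_t)&\text{for }0<z<1,\\(c/\sigma,\ 0)&\text{for }1<z<2,\end{cases}\qquad\nu=\frac1\sigma .
\end{equation}

\begin{lemma}\label{free}
For small $\sigma>0$, system \eqref{p system} with the data \eqref{two layer} has a solution $(u_0,t_0)\in X\times\R^3$ with $\max w_+>\frac14$. The derivative of the system with respect to $(u,t)$ at this solution is surjective, with one-dimensional kernel. The functions $w_q$ and $p$ converge to their limits at the rate $e^{-\gamma|q|}$, together with two derivatives in $q$.
\end{lemma}

\begin{proof}
Write
\[
 w=\sigma v\ \text{ for }1<z<2,\qquad w=\tilde w+\sigma z\,v(q,2-z)\ \text{ for }0<z<1,
\]
where $\tilde w$ vanishes at $z=0$ and $z=1$. The surface condition becomes $p=v$ at $z=2$. Thus $(\tilde w,v,p)$ ranges over a space that does not depend on $\sigma$, and this space is isomorphic to $X$ when $\sigma>0$. In the upper layer the equations are
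\[
 v_z=\frac1\sigma\Big(\frac{\ell}{\sqrt{1-2\sigma p/c}}-1\Big),\qquad
 p_z+c\Big(\frac{\sqrt{1-2\sigma p/c}\ v_q}{\ell}\Big)_q=0,\qquad\ell=\sqrt{1+\sigma^2v_q^2}.
\]
So the whole system is analytic in $\sigma$ near $0$.

At $\sigma=0$ the system is triangular. The lower part is the channel problem for $(\tilde w,p)$. The upper part is
\begin{equation}\label{lid}
 cv_z=p,\qquad p_z+cv_{qq}=0,\qquad(p-v)|_{z=2}=0,
\end{equation}
with $p(\cdot,1)$ prescribed by the lower layer. The Sturm--Liouville problem for \eqref{lid} has one negative eigenvalue, $-k^2$, with eigenfunction $\cosh k(z-1)$. Its other eigenvalues exceed $\pi^2/4$. Hence \eqref{lid} is injective on $X$, with index $-2$.

Taking the Fourier transform in $q$, with dual variable $\omega$, we find
\[
 \widehat{v_q}(\omega,z)=\frac{c\omega\cosh\omega(2-z)-\sinh\omega(2-z)}{c\omega\,(\cosh\omega-c\omega\sinh\omega)}\ \widehat{p_q}(\omega,1).
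\]
The only poles of the multiplier in $|\operatorname{Im}\omega|\le\gamma$ are simple ones at $\omega=\pm k$. So \eqref{lid} is solvable in $X$ exactly when $p$ satisfies Lemma~\ref{channel}(ii).

Lemma~\ref{channel} therefore provides a solution at $\sigma=0$. The linearization in $(\tilde w,v,p,t)$ has index $0-2+3=1$. By Lemma~\ref{channel}(iii), its kernel is one-dimensional, so it is surjective. The implicit function theorem gives solutions for small $\sigma$, and the linearization keeps these properties. The same argument works with two more derivatives in $q$ in the definition of the spaces, which gives the last assertion.
\end{proof}

\subsection{Proof of the main existence result}
It remains to remove the discontinuity in the data.

\begin{proof}[Proof of Theorem~\ref{thm bore}]
Fix a small $\sigma$, and take $(u_0,t_0)$ from Lemma~\ref{free}. For small $\epsilon>0$, let $m^\epsilon$ be smooth and nondecreasing, equal to $1$ on $[0,1]$ and to $c/\sigma$ on $[1+\epsilon,2]$. Let $N_t^\epsilon$ be a smooth convex combination of $N_t$ and the constant $\epsilon$, equal to $N_t$ on $[0,1]$ and to $\epsilon$ on $[1+\epsilon,2]$. It is positive for $t$ near $t_0$.

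Because $p_0$ is uniformly continuous, $m^\epsilon-2p_0$ has a positive lower bound independent of $\epsilon$. So the operators defined by \eqref{p system} with these data have uniformly bounded second derivatives near $(u_0,t_0)$. By dominated convergence, their values at $(u_0,t_0)$ tend to zero in $Y$ as $\epsilon\to0$.

Append one linear condition that removes the kernel in Lemma~\ref{free}, and let $\mathcal L_0$ be the resulting invertible linearization. For $s\in[0,1]$, let $\mathcal L_{\epsilon,s}$ be the corresponding linearization at $(u_0,t_0)$ for the data $(1-s)(m,N_t)+s(m^\epsilon,N_t^\epsilon)$. It has the form described in Section~\ref{sec fred}, with $J$ replaced by $\ell m/\Xi$.

As $\epsilon\to0$, the coefficients converge boundedly almost everywhere. So the eigenvalues at the two ends converge, uniformly in $s$. None of the limits equals $\gamma^2$, since otherwise $\mathcal L_0$ would not have closed range. Apply Lemma~\ref{estimate}, together with the evident estimate for the laminar block. We obtain
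\[
 \|(\dot u,\dot t)\|\le C\big(\|\mathcal L_{\epsilon,s}(\dot u,\dot t)\|+\|\dot w\|_{L^2(|q|<C)}+\|\dot u_+\|_{L^2}+|\dot t|\big),
\]
with $C$ independent of $\epsilon$ and $s$.

The last three terms can be dropped for small $\epsilon$. Otherwise there are unit vectors whose images tend to zero along a sequence $\epsilon\to0$. A weak limit lies in $\ker\mathcal L_0=\{0\}$. The three terms then tend to zero by compactness, which contradicts the estimate.

The method of continuity in $s$ now shows that $\mathcal L_{\epsilon,1}$ is invertible, with a uniformly bounded inverse. The contraction mapping theorem gives an exact solution $(u,t)$ for the smooth data, and it tends to $(u_0,t_0)$ as $\epsilon\to0$. For small $\epsilon$ it still has $\max w_+>\frac14$.

Finally, set
\[
 \rho(z):=1+\sigma\int_z^2N_t^\epsilon\,ds,\qquad U:=\sqrt{m^\epsilon/\rho},\qquad\mu:=1/\sigma .
\]
Then $-\mu\rho_z=N_t^\epsilon>0$ and $\mu\rho(2)=\nu$. So $u$ is a bore for smooth, strictly stable data, with density contrast $O(\sigma)$. Rescaling the depth from $2$ to $1$ completes the proof.
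\end{proof}

\appendix

\section{Proofs from Section~\ref{sec lin}}\label{app proofs}

\begin{proof}[Proof of Lemma~\ref{tails}]
After relabeling and reflecting, we may assume that $w\to0$ as $q\to+\infty$. By interpolation, all derivatives of $w$ tend to zero as well. The quantity \eqref{flow force} therefore vanishes.

(a) This is a case of normal hyperbolicity \cite{Mielke}; here is a direct argument. Split $w=w^c+w^h$ according to the negative and positive eigenvalues of \eqref{SL}, and let $e(q):=\sup_z|\nabla w(q,z)|$. The form $Q$ at $w=0$ is coercive on the positive modes. Test the equation with $w^h$, a cutoff near $q=0$, and the weight $e^{-2\beta|q-q_0|}$, for a small $\beta>0$. This gives
\[
 \|w^h\|^2_{H^1(|q-q_0|<1)}\le Ce^{-2\beta q_0}+C\int_0^\infty e^{-2\beta|s-q_0|}e(s)^4\,ds .
\]
The negative modes enter \eqref{flow force} with a positive sign. Hence $\|w^c\|_{L^2_z}^2\le C\|w^h\|^2_{H^1_z}+Ce^3$ at each $q$. By the Schauder estimate, $e(q_0)\le C\|w\|_{L^2(|q-q_0|<1)}$. Altogether,
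\[
 e(q)^2\le Ce^{-2\beta q}+C\int_0^\infty e^{-2\beta|s-q|}e(s)^3\,ds .
\]
Multiply by $\min(e^{\beta q},M)$ and take the supremum. Since $e\to0$, the contribution of large $s$ can be absorbed. Letting $M\to\infty$ gives exponential decay.

(b) We first show that $w$ cannot decay faster than every exponential, using the frequency method of Agmon and Nirenberg \cite{AN}. Put
\[
 I:=\int_0^1\frac{mw^2}{J}\,dz,\qquad D:=\int_0^1\frac{mww_q}{J}\,dz,\qquad T:=\int_0^1\frac{mw_q^2}{J}\,dz .
\]
Let $\delta:=\sup_z|w_z|$ and $\delta_1:=\sup_z|w_{qz}|$. Both are integrable in $q$, and $\delta\le CI^{1/8}$ by interpolation in $z$.

By \eqref{flow force} and the trace inequality, $\int w_z^2\,dz\le C(T+I)$. We also have the identity
\[
 pw_z-\frac{mw_z^2}{J}=-\frac{mw_z|\nabla w|^2}{2J^2}.
\]
Using it together with \eqref{height} and \eqref{flow force}, we find
\[
 D'=2T+O(\delta)(T+I),\qquad I'=2D+O(\delta_1)I .
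\]
Where $I>0$, let $\omega:=-D/I$. Since $D^2\le TI$, for large $q$ we get
\[
 \omega'\le C\delta\omega^2+C\delta+C\delta_1|\omega| .
\]
Moreover, $\omega I^{1/8}=-4(I^{1/8})'+O(\delta_1)$. So on any interval where $\omega\ge1$,
\[
 (\log\omega)'\le-C(I^{1/8})'+C(\delta+\delta_1),
\]
and the integral of the right side is bounded.

By unique continuation, $I>0$ at some large $q$. From that point on, $\omega$ is bounded above and $I$ cannot reach zero. Hence $I\ge ce^{-Cq}$.

Let $\kappa<\infty$ be the supremum of the exponential rates at which $w$ decays. The nonlinear terms in \eqref{height} decay at every rate less than $2\kappa$. By separation of variables, $w$ is then a finite sum of terms $b_je^{-\sqrt{\Lambda_j}\,q}\varphi_j$, plus a remainder that decays at a rate greater than $\kappa$. By the definition of $\kappa$, the leading term has $\sqrt{\Lambda_j}=\kappa$ and $b_j\ne0$.
\end{proof}

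\begin{proof}[Proof of Lemma~\ref{estimate}]
Consider \eqref{weak} with $A$ replaced by $A^\pm$. Multiply by $e^{\pm\gamma q}$, expand in eigenfunctions, and take the Fourier transform in $q$. The form becomes multiplication by $(\omega\pm i\gamma)^2+\Lambda_j$. Since $\gamma\ne0$ and $\gamma^2\ne\Lambda_j$, this has modulus at least $c(1+\omega^2+|\Lambda_j|)$. So the limiting forms are invertible on the weighted $H^1$ spaces, and the same holds with $\gamma$ replaced by $-\gamma$.

Combine this with G\aa rding's inequality on a bounded region, using a partition of unity. We obtain the stated estimate for $v$ in the weighted $H^1$ norm. Applying that estimate to first and second difference quotients in $q$ bounds $v$ in the weighted space $L^2_zH^3_q\cap H^1_zH^2_q$. Finally, $\dot P=Y_v-A^{22}f_1$ is bounded in $L^2_zH^2_q$, and the second equation bounds $\dot P_z$ in $L^2_zH^1_q$.
\end{proof}

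\section{Quoted results}\label{app quotes}

The first statement collects, in our notation, Lemma~3.1, Theorem~4.8, and Theorem~4.13 of \cite{CWW}.

\begin{theorem}[Chen, Walsh, and Wheeler]\label{quoted CWW}
Consider \eqref{height} with a free surface and stable data.
\begin{enumerate}[label=\rm(\roman*)]
\item Let $F\ge\Fcr$. The solution of $\Phi_z=\Pi/m$, $\Pi_z=-N\Phi$ with $(\Phi,\Pi)(0)=(0,1)$ has $\Pi>0$ on $[0,1]$ and $\Pi(1)\ge\nu\Phi(1)$. Equality holds if and only if $F=\Fcr$.
\item There is no bore with $w_+\ge0$ or with $w_+\le0$.
\item Let $F>\Fcr$. A solitary wave with $w>0$ for $0<z\le1$ is even after a translation, and then $w_q<0$ for $q>0$ and $0<z\le1$.
\end{enumerate}
\end{theorem}

We also use the following classical facts \cite{HW}.

\begin{theorem}[Unique continuation]\label{quoted UC}
Let $v\not\equiv0$ solve a homogeneous linear elliptic equation of second order, with smooth coefficients, in a connected planar domain. Then $v$ does not vanish to infinite order at any point, and the points where $v=|\nabla v|=0$ are isolated. In particular, $v$ cannot have zero Cauchy data on an arc.
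\end{theorem}

\end{document}
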